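\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\bfe}{\mathbf e}
\newcommand{\bfa}{\mathbf a}
\newcommand{\tv}{\tilde v}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\title[Multi-solitons in dimension two]{Asymptotic stability and modified scattering for multi-solitons of two dimensional nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
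We study sums of solitons with distinct velocities for two dimensional Schr\"odinger equations whose nonlinearity vanishes to order $p\ge2$ at the origin. This includes the long range nonlinearity $|u|u$. The solitons may be large, and each is either free or trapped by a moving potential. We show that if the linearization at each soliton has the integrable local decay $(t\log^2t)^{-1}$, then the sum is asymptotically stable, after one parameter is adjusted for each linearly unstable soliton. The radiation satisfies
$$|\rho(t,x)|\les\min\Big(\frac1t,\frac{w}{t\log^2t}\Big),$$
where $w$ is the squared logarithm of the distance to the nearest soliton, and it undergoes modified scattering. For small solitons trapped by moving potentials we verify all the hypotheses.
\end{abstract}
\maketitle

\section{Introduction}

The free Schr\"odinger evolution in the plane,
$$e^{it\Delta}F(x)=\frac1{4\pi it}\int_{\R^2}e^{i|x-y|^2/4t}F(y)\,dy,$$
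decays like $|t|^{-1}$, a rate which just fails to be integrable. Schlag \cite{Sc} proved the same decay for $H=-\Delta+V$ when zero is regular, that is, when $H\psi=0$ has no nonzero bounded solution. In that case the local decay is better. Refining a result of Murata \cite{Mur}, Erdo\u{g}an and Green \cite{EGw} showed that for $|V|\les\la x\ra^{-3-}$,
\begin{equation}\label{EG}
\|w^{-1}e^{itH}P_{ac}F\|_\infty\les\frac{\|wF\|_1}{|t|\log^2|t|},\qquad |t|>2,\quad w=\log^2(2+|x|).
\end{equation}
They extended \eqref{EG} to matrix operators in \cite{EGm}. Toprak \cite{Top} found that at an s-wave resonance it holds after a rank one term of size $1/t$ is subtracted. A stated motivation for these estimates is the asymptotic stability of solitons and multi-solitons in low dimensions. We prove this stability for multi-solitons in the plane.

Consider
\begin{equation}\label{nls}
i\partial_tu=-\Delta u+\sum_{j=1}^nV_j(x-v_jt)u+N(u),\qquad N(u)=g(|u|)u,\quad x\in\R^2.
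\end{equation}
The velocities $v_j$ are distinct. The $V_j$ are real Schwartz functions, any or all of which may vanish. The function $g$ is real and smooth on $(0,\infty)$, with
$$|g^{(l)}(s)|\le C_ls^{1-l},\qquad 0<s\le1,\quad l\ge0.$$
Thus $N$ may be any real linear combination of powers $|u|^{p-1}u$ with $p\ge2$.

A \emph{soliton} for a potential $V$ is a positive $\phi\in H^2$ with $(-\Delta+V+\omega)\phi+N(\phi)=0$, $\omega>0$. The linearization at $\phi$ acts on $\vec\eta=(\eta,\bar\eta)^T$. With $\sigma_3=\mathrm{diag}(1,-1)$ and $a=\phi g'(\phi)/2$, it is
\begin{equation}\label{Hdef}
\cH=\sigma_3(-\Delta+\omega)+\cV,\qquad \cV=\begin{bmatrix}V+g(\phi)+a&a\\-a&-V-g(\phi)-a\end{bmatrix}.
\end{equation}
Put $\|F\|_{(m)}=\|\la x\ra^mF\|_2$ and $\sigma=5/4$. We make the following assumptions on a soliton.

\smallskip\noindent
A1) $\phi$ lies on a $C^1$ curve $\omega'\mapsto\phi_{\omega'}\in H^2$ of solitons, defined for $\omega'$ near $\omega$.

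\smallskip\noindent
A2) For some $0<c<\omega$, the spectrum of $\cH$ in the strip $|\Re z|\le c$ consists of zero and possibly one pair of simple eigenvalues $\pm i\nu$, $\nu>0$. The algebraic multiplicity of zero is $6$ if $V=0$ and $2$ if $V\ne0$.

\smallskip\noindent
A3) If $P_d$ is the Riesz projection for this strip and $P_c=I-P_d$, then
$$\|e^{-it\cH}P_cF\|_{(-\sigma)}\les\frac{\|F\|_{(\sigma)}}{(t+2)\log^2(t+2)},\qquad t\ge0.$$

If $\pm i\nu$ are present we call $\phi$ \emph{unstable}, and we fix an eigenvector $\vec Y$ for $i\nu$. Otherwise we set $Y=0$.

Theorem 1.1 of \cite{EGm} states that $\cH$ satisfies \eqref{EG} if $V+g(\phi)\le0$, $V+g(\phi)+\phi g'(\phi)\le0$, there are no embedded eigenvalues, and the thresholds $\pm\omega$ are regular. Under these conditions A3) therefore holds whenever $\cH$ has no eigenvalues besides those in A2).

Let $\|F\|_\Sigma=\|F\|_{H^2}+\|F\|_{(2)}$, and let
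$$G_vF(x)=e^{i(v\cdot x/2-|v|^2t/4)}F(x-vt)$$
be the Galilean transformation at time $t$. Our main result is the following.

\begin{theorem}\label{main1}
For $1\le j\le n$, let $\phi_j$ be a soliton for $V_j$ with frequency $\omega_j$ which satisfies A1)--A3), and let $\gamma_j\in\R$. Let $t_0$ be sufficiently large, $\eps=t_0^{-20}$, and $\|u_0\|_\Sigma\le\eps^2$. Then there are $b_j\in[-\eps,\eps]$, one for each unstable soliton, such that the solution of \eqref{nls} with
\begin{equation}\label{data}
u(t_0)=\sum_jG_{v_j}e^{i(\omega_jt_0+\gamma_j)}(\phi_j+b_jY_j)+u_0
\end{equation}
exists for all $t\ge t_0$ and has the form
$$u(t)=\sum_jG_{v_j^+}\big[e^{i\theta_j(t)}\phi_{j,\omega_j^+}(\cdot-y_j(t))\big]+\rho(t).$$
Here $v_j^+=v_j$ and $y_j=0$ if $V_j\neq0$, and the following hold.

(i) $|\omega_j^+-\omega_j|+|v_j^+-v_j|\les\eps$ and $|\dot\theta_j-\omega_j^+|+|\dot y_j|\les\eps/(t\log^4t)$. In particular $\theta_j(t)-\omega_j^+t$ and $y_j(t)$ converge.

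(ii) With $w=\log^2(2+\min_j|x-v_j^+t|)$,
$$|\rho(t,x)|\les\eps\min\Big(\frac1t,\frac{w}{t\log^2t}\Big).$$

(iii) There is $W\in L^2\cap L^\infty$ such that
$$\Big\|\rho(t)-\frac{e^{i|x|^2/4t}}tW\Big(\frac xt\Big)\exp\Big(-i\int_{t_0}^tg\big(|W(x/t)|/s\big)ds\Big)\Big\|_2\les\frac\eps{\sqrt t}.$$
Moreover $t|\rho(t,t\xi)|\to|W(\xi)|$ uniformly in $\xi$, and $|W|$ is continuous and vanishes at each $v_j^+$.
\end{theorem}

If no soliton is unstable, nothing is adjusted and the theorem describes a full neighborhood of the multi-soliton. For $g(s)=\lambda s$ the phase in (iii) is $\lambda|W|\log(t/t_0)$. For $g(s)=\lambda s^{p-1}$ with $p>2$ it converges, and $\rho$ scatters. The size of $t_0$ expresses the separation of the solitons; no lower bound on the relative velocities is imposed. In the next case all the assumptions can be checked.

\begin{theorem}\label{main2}
Let $N(u)=\lambda|u|^{p-1}u$ with $p\ge2$ and $\lambda\in\R\setminus\{0\}$. Suppose that each $-\Delta+V_j$ has exactly one negative eigenvalue and that zero is regular. Then the sufficiently small solitons which bifurcate from these eigenvalues satisfy A1)--A3) and are not unstable. Hence Theorem~\ref{main1} applies to their sum with no parameters $b_j$.
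\end{theorem}

Asymptotic stability of multi-solitons was proved in dimensions $d\ge3$ by Rodnianski--Schlag--Soffer \cite{RSS} and Perelman \cite{Per}, for short range nonlinearities and under spectral assumptions of the above kind. Chen and Moutinho \cite{ChM} treat supercritical powers on the line. In the plane, orbital stability was studied by Martel--Merle--Tsai \cite{MMT}, but we know of no earlier asymptotic stability theorem for multi-solitons, for any power.

For a single soliton in the plane, Mizumachi \cite{Miz} and Cuccagna--Tarulli \cite{CT} consider nonlinearities which are at least cubic. Kirr and Zarnescu \cite{KZ} reach $p>5/2$ for small trapped solitons. The power $p=2$ is long range. Without solitons and potentials, modified scattering for small data is due to Hayashi and Naumkin \cite{HN}, and Murphy and Nakanishi \cite{MN} showed that ordinary scattering to solitons fails for such powers. Modified scattering around one soliton on the line is proved in \cite{Ch,CG,Li}.

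\medskip\noindent{\bf Remarks.}
\begin{enumerate}
\item As in \cite{RSS,Per}, the spectral assumptions on free solitons are hypotheses, and we do not verify them. For $N(u)=-|u|^{p-1}u$ with $p>3$, A1) and A2) are known (see \cite{CGNT}), and non-threshold embedded eigenvalues are excluded in \cite{Kim}. What remains in that case is the regularity of the thresholds and the absence of nonzero eigenvalues in $(-\omega,\omega)$.
\item A3) excludes internal modes. By \cite{Top} it also excludes s-wave resonances. These cases are not treated here.
\item We do not prove that the $b_j$ are unique, and the power of $t_0$ in $\eps$ is not optimized.
\end{enumerate}

The proof has three main steps. First, $N(\rho)$ does not decay in $L^1$, so \eqref{EG} cannot be applied to it directly. We remove a phase which depends only on time and use a local decay estimate for outgoing sources. Second, we commute the equation with a correction of $(x+2it\nabla)^2$ at each soliton. The corrected quantity may grow like $t^{1/2}\log^{-3/2}t$, and the solitons interact through an operator which gains a power of $t$. Third, the logarithmic gain is enough to control an ordinary differential equation for the profile.

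We use several earlier ideas. The splitting $P_c=P_++P_-$ is due to Buslaev and Perelman \cite{BP}. Corrections of $x+2it\nabla$ by a potential appear in \cite{CGV}, and the averaging in the last step is a form of the wave packet method of \cite{IT}. Terminal conditions for the parameters and their topological selection are in the spirit of \cite{Sc3,CMM}.

\section{Linear case}

Throughout, $t\ge t_0$, and implicit constants do not depend on $t_0$ or on the final time $T$. We write
$$L=\log t,\qquad k=k(t)=\frac1{tL^2},\qquad\kappa(s)=k(s+2),\qquad\la x\ra_t=\la x/\sqrt t\ra,$$
and $\|F\|_{(2,m)}=\|\la x\ra^mF\|_{H^2}$. Since $\kappa$ is integrable and doubling, $\kappa*\kappa\les\kappa$ and $\int_{t_0}^t\kappa(t-s)k(s)\,ds\les k(t)$.

Let $M=e^{i|x|^2/4t}$ and $J=x+2it\nabla$. Then
$$J^2=-4t^2M\Delta M^{-1},\qquad M^{-1}G_vMF=F(\cdot-vt).$$
The operators $J$, $G_v$ and $i\partial_t+\Delta$ commute with each other, and
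\begin{equation}\label{lens}
(i\partial_t+\Delta)\big[t^{-1}MU(t,x/t)\big]=t^{-1}M\,(i\partial_tU+t^{-2}\Delta U)(t,x/t).
\end{equation}

\subsection{The free evolution}

\begin{lemma}\label{smooth}
Let $(i\partial_t+\Delta)z=F_1+F_2+F_3$. With time norms taken on $[t_0,t]$,
$$\|z(t)\|_2\les\|z(t_0)\|_2+\|F_1\|_{L^1L^2}+\|F_2\|_{L^2L^{2,\sigma}}+L\|F_3\|_{L^2(L^1\cap L^2)}.$$
If $F_2=0$, the same bound holds for $\|z\|_{L^2L^{2,-\sigma}}$.
\end{lemma}
\begin{proof}
Polar coordinates in frequency and Plancherel's theorem in time give $\sup_x\int|e^{is\Delta}F(x)|^2ds\les\|F\|_2^2$. Since $\la x\ra^{-\sigma}\in L^2$, this and its dual handle the data, $F_1$ and $F_2$. Next, $e^{is\Delta}$ maps $L^1\cap L^2$ to $L^2+L^\infty$ with norm $O(\la s\ra^{-1})$. So the contribution $z_3$ of $F_3$ obeys the stated bound in $L^2(L^2+L^\infty)$ by Young's inequality. Finally $\|z_3(t)\|_2^2\le2\int|\la F_3,z_3\ra|\,ds$.
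\end{proof}

The following lemma measures the effect of one soliton on another.

\begin{lemma}\label{cross}
Let $|v|\gtrsim1$. Suppose that $(i\partial_t+\Delta)z=F$, where $F$ is supported in $S\le s\le2S$ and $z(S)=0$. Then
$$\|z\|_{L^2([S,t];L^{2,-8})}\les L^{1/2}S^{-1/4}\|\la x-vs\ra^\sigma F\|_{L^2L^2}.$$
\end{lemma}
\begin{proof}
Write $z=s^{-1}MU(s,x/s)$, $F=s^{-1}M\tilde F(s,x/s)$ and $\tau=-1/s$. By \eqref{lens}, $(i\partial_\tau+\Delta)U=s^2\tilde F$ on an interval of length $1/S$. For fixed points $\xi,\xi'$ at distance $r$, Duhamel's formula is a convolution in $\tau$ with $(4\pi i\tau)^{-1}e^{ir^2/4\tau}\mathbf 1_{(0,1/S)}$. By van der Corput's second derivative test, the Fourier transform of the piece $\tau\sim\tau_1$ is $O(\min(1,\tau_1^{1/2}/r))$. Summing over dyadic $\tau_1$, the convolution has norm $O(S^{-1/4}r^{-1/2})$ on $L^2_\tau$. Hence
$$\|U(\cdot,\xi)\|_{L^2_\tau}\les S^{3/4}\int|\xi-\xi'|^{-1/2}\|\tilde F(\cdot,\xi')\|_{L^2_s}\,d\xi'\les S^{-1/4}I(\xi)^{1/2}\|\la x-vs\ra^\sigma F\|_{L^2L^2},$$
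where $I(\xi)=\int|\xi-\xi'|^{-1}S^2\la S(\xi'-v)\ra^{-2\sigma}d\xi'$. We have $I\les1$ for $|\xi|\le|v|/2$, and $I\les S$ everywhere. For $S'\ge S$ it follows that
$$\int_{S'}^{2S'}\|z\|_{(-8)}^2ds\les\int S'^2\la S'\xi\ra^{-16}\|U(\cdot,\xi)\|^2_{L^2_\tau}d\xi\les S^{-1/2}\|\la x-vs\ra^\sigma F\|_{L^2L^2}^2.$$
There are $O(L)$ dyadic values of $S'$.
\end{proof}

Next we consider outgoing data $Mq$. For compactly supported $q\in H^1$ let
$$\mu_t(q)=\int\la x\ra_t^{-4}|q|\,dx+\min\Big(t\int\la x\ra_t^{-15/8}|\Delta q|\,dx,\ t^{1/2}\int\la x\ra_t^{-7/8}|\nabla q|\,dx\Big).$$

\begin{lemma}\label{out}
Let $\mu=\mu_t(q)$. Then $\|e^{is\Delta}(Mq)\|_{(-8)}\les\mu(st)^{-1/2}$ for $s>0$. There is a constant $c_q=O(\mu)$ such that
$$\|e^{is\Delta}(Mq)-c_q/s\|_{(-8)}\les\mu s^{-1}(t/s)^{1/16},\qquad s\ge t.$$
\end{lemma}
\begin{proof}
By scaling it suffices to take $t=1$. By \eqref{lens},
$$e^{is\Delta}(Mq)(x)=\frac{e^{i|x|^2/4(1+s)}}{1+s}(e^{i\tau\Delta}q)(x'),\qquad\tau=\frac s{1+s},\quad x'=\frac x{1+s}.$$
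Integrating $\partial_ze^{z\Delta}q$ from $1$ to $i\tau$, we obtain
$$e^{i\tau\Delta}q=e^\Delta q+\cK_\tau*\Delta q=e^\Delta q+\nabla\cK_\tau*\nabla q,\qquad\cK_\tau(y)=-\frac1{4\pi}\int_1^{-i/\tau}e^{-|y|^2z/4}\frac{dz}z.$$
The last path follows the unit circle to $-i$ and then the imaginary axis. One integration by parts gives $|\cK_\tau|\les\tau^{-1/2}\la y\ra^{-2}$. Also
$$\nabla\cK_\tau=\frac y{2\pi|y|^2}\big(e^{-|y|^2/4}-e^{i|y|^2/4\tau}\big)=O(\tau^{-1/2}\la y\ra^{-1}).$$
Thus $|e^{i\tau\Delta}q(x')|\les\tau^{-1/2}\la x\ra^4\mu$, which proves the first claim.

For $\tau\in[\frac12,1]$, the first derivatives in $(\tau,y)$ of $\cK_\tau$ are $O(1)$, and those of $\nabla\cK_\tau$ are $O(\la y\ra)$. Interpolating with the bounds above, for $s\ge1$ we get
\begin{align*}
|\cK_\tau(x'-y)-\cK_1(-y)|&\les\la x\ra^2s^{-1/16}\la y\ra^{-15/8},\\
|\nabla\cK_\tau(x'-y)-\nabla\cK_1(-y)|&\les\la x\ra^2s^{-1/16}\la y\ra^{-7/8}.
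\end{align*}
So with $c_q=e^{i\Delta}q(0)$ we have $|e^{is\Delta}(Mq)(x)-c_q/s|\les\la x\ra^6s^{-17/16}\mu$.
\end{proof}

\subsection{The evolution linearized at one soliton}

Along the curve in A1) we have, locally uniformly in $\omega$,
\begin{equation}\label{phi}
|\nabla^l\phi|\les_l\phi\les e^{-c_0|x|}
\end{equation}
for some $c_0>0$. The decay follows from the maximum principle. The derivative bounds follow by induction from Harnack's inequality and interior estimates. In particular $\cV$ stays in a bounded subset of the Schwartz space $\mathcal S$.

We call an operator \emph{localizing} if it maps $\la x\ra^mH^l$ to $\la x\ra^{-m}H^l$ for all $l,m\ge0$. Let $E_\pm=(I\pm\sigma_3)/2$ and $\mathcal C(F_1,F_2)=(\bar F_2,\bar F_1)$. Note that $\mathcal C\cH\mathcal C=-\cH$.

\begin{lemma}\label{proj}
Let $\cH_*$ be of the form \eqref{Hdef}, with $\phi=0$ allowed. Suppose that it has no spectrum on the lines $\Re z=\pm c$, where $0<c<\omega_*$, and that it satisfies A3). Let $\cH$ be of the same form, with $\cV$ in a fixed bounded subset of $\mathcal S$ and with $\delta=|\omega-\omega_*|+\|\cV-\cV_*\|_\infty$ small. Then the following hold uniformly.

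(a) There are bounded operators $P_\pm$ commuting with $\cH$ such that $P_++P_-=P_c$, $P_\pm P_d=P_dP_\pm=0$ and $P_-=\mathcal CP_+\mathcal C$. The operators $B=P_+-E_+$ and $[\nabla,P_+]$ are localizing. So are $P$ and $[\nabla,P]$, where $P$ is the Riesz projection for a fixed contour in the strip which avoids the spectrum of $\cH_*$.

(b) $\cH$ satisfies A3).
\end{lemma}
\begin{proof}
Let $R(z)=(\cH-z)^{-1}$, and let $R_0(z)$ be the resolvent for $\cV=0$. In the strip, $R_0(z)$ is convolution with a kernel whose polynomially weighted $L^1$ norms are $O(\la z\ra^{-1})$. On the lines and contours, $R(z)$ has norm $O(\la z\ra^{-1})$ on $H^l$, by Neumann series and elliptic regularity. Therefore
$$R-R_0=-R_0\cV R_0+R_0\cV R\cV R_0\qquad\text{and}\qquad[\nabla,R]=-R(\nabla\cV)R$$
are localizing, with bounds $O(\la z\ra^{-2})$. Define, as strong limits,
$$P_\pm=\frac12\pm\frac1{2\pi}\lim_{A\to\infty}\int_{-A}^AR(\pm c+i\tau)\,d\tau.$$
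For $\cV=0$ these are $E_\pm$, and the Riesz projections in the strip vanish. This proves the existence of the limits and the localization claims. The identities follow from Cauchy's theorem, from evaluation on the finite dimensional range of $P_d$, and from $\mathcal CR(z)\mathcal C=-R(-\bar z)$.

For (b), let $\zeta=e^{-it\cH}P_cF$ and $\zeta_\pm=P_\pm\zeta$. Since $(\sigma_3-I)E_+=0$,
$$i\partial_t\zeta_+=(\cH_*+\omega-\omega_*)\zeta_++(\cV-\cV_*)\zeta_++(\omega-\omega_*)(\sigma_3-I)B\zeta.$$
Also $P_{d,*}\zeta_+=(P_{d,*}-P_d)\zeta_+$. By interpolation, $\cV-\cV_*$ and $P_{d,*}-P_d$ have norm $O(\delta^{1/2})$ from $L^{2,-\sigma}$ to $L^{2,\sigma}$. The same applies to $\zeta_-$. Thus A3) for $\cH_*$ gives
$$\|\zeta\|_{(-\sigma)}\les\kappa\|F\|_{(\sigma)}+\delta^{1/2}\kappa*\|\zeta\|_{(-\sigma)}.$$
Since $\kappa*\kappa\les\kappa$, the last term can be absorbed.
\end{proof}

Put $\cA=\cH-\omega=\cA_0+\cV$ and $\bfe=(1,0)^T$. As $\cA_0=\mathrm{diag}(-\Delta,\Delta-2\omega)$, Lemma~\ref{smooth} applies to $i\partial_t-\cA_0$. Given a path $y(t)$, we write $\cA(t)$, $\cV(t)$, $P_d(t)$, and so on, for the operators translated by $y(t)$.

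\begin{prop}\label{lin}
Let $\sup|y|$ be small, and let $\zeta\in C([t_0,T];L^2)$ solve $(i\partial_t-\cA(t))\zeta=F'+F''$.

(a) Suppose that $F''=M(q_1+q_2)\bfe$ and
$$\mu_t(q_1)+\mu_t(q_2)\le t^{-1}L^{-9/4},\qquad\|F'\|_{(\sigma)}+\|P_d(t)\zeta\|_2\le k,\qquad t_0^2\|\zeta(t_0)\|_{(\sigma)}\le1.$$
Then $\|\zeta(t)\|_{(-8)}\les k(t)$.

(b) Let $(i\partial_t-\cA_0)\zeta^0=F''$ and $\zeta^0(t_0)=\zeta(t_0)$. Then on each interval $[t_0,t]$,
$$\|\zeta\|_{L^2L^{2,-8}}\les\|\zeta^0\|_{L^2L^{2,-8}}+\|F'\|_{L^2L^{2,\sigma}}+\|P_d(\cdot)\zeta\|_{L^2L^2}.$$
\end{prop}
\begin{proof}
Use Duhamel's formula for the fixed operator $\cA$. The differences $\cV(t)-\cV$ and $P_d(t)-P_d$ have norm $O(|y|)$ from $L^{2,-8}$ to $L^{2,\sigma}$. By A3) their contributions can be absorbed, both in the norm $\sup k^{-1}\|\zeta\|_{(-8)}$ and in $L^2L^{2,-8}$. Part (b) now follows from Young's inequality, applied to $\zeta-\zeta^0$, which has zero data and source $F'+\cV(t)\zeta^0$.

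In (a), the data and $F'$ are handled by A3) and $\kappa(t-t_0)\les t_0^2k(t)$. For the remaining term, note that for scalar $F$ Duhamel's formula gives
\begin{equation}\label{duh}
\|e^{-is\cA}P_c(F\bfe)\|_{(-8)}\les\alpha(s)+\kappa*\alpha(s),\qquad\alpha(s)=\|e^{is\Delta}F\|_{(-8)}.
\end{equation}
Take $F=Mq$ at time $t$, and let $\mu=\mu_t(q)$. By Lemma~\ref{out} the left side of \eqref{duh} is $O(\mu(st)^{-1/2})$.

For $s\ge2t$ we do better. The function $\varphi_0=ie^{-|x|^2/4}$ satisfies $e^{is\Delta}\varphi_0=1/s+O(\la x\ra^2/s^2)$. Apply A3) to $c_q\varphi_0$, and \eqref{duh} to $F-c_q\varphi_0$. For the latter function, $\int_0^\infty\alpha\les\mu\log t$, and $\alpha(s)\les\mu s^{-1}(t/s)^{1/16}$ when $s\ge t$. Hence
$$\|e^{-is\cA}P_c(Mq\bfe)\|_{(-8)}\les\mu\big[\kappa(s)\log t+s^{-1}(t/s)^{1/16}\big],\qquad s\ge2t.$$
The contribution of $F''$ at time $t$ is therefore bounded by
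$$\int_{t_0}^{\max(t_0,t/3)}\frac{k(t)\log s+t^{-1}(s/t)^{1/16}}{s\log^{9/4}s}\,ds+\int_{t/3}^t\frac{ds}{tL^{9/4}\sqrt{t(t-s)}}\les k(t).\qedhere$$
\end{proof}

\section{Nonlinear case}

In this section we reduce Theorem~\ref{main1} to an a priori estimate, Theorem~\ref{apriori}, and then prove that estimate.

The map $N$ is locally $C^{1,1}$, and $|D^lN(u)|\les|u|^{2-l}$ for bounded $u\ne0$. The second order chain rule holds almost everywhere for $H^2$ functions if we set $D^2N(0)=0$. Using
\begin{equation}\label{GN}
\|\nabla F\|_4^2\les\|F\|_\infty\|\Delta F\|_2,
\end{equation}
one sees that $N$ is continuous on $\Sigma$, with $\|N(u)\|_\Sigma\le C(\|u\|_\infty)\|u\|_\Sigma$. Kato's argument (see \cite[Chapter 4]{Caz}) then gives local solutions in $C_t\Sigma$. They depend continuously on the data and persist while $\|u\|_\infty$ is bounded.

Let $\bfa$ denote the collection of the $b_j$ and of the parameters $(\gamma_j',\omega_j',z_j,v_j')$, where $z_j=v_j'=0$ if $V_j\ne0$. Let $u$ have the data \eqref{data}. Put $\tilde\omega_j=\omega_j+\omega_j'$, $\tv_j=v_j+v_j'$, and
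$$u=\sum_jQ_j+\rho,\qquad Q_j=G_{\tv_j}\big[e^{i\theta_j}\phi_{j,\tilde\omega_j}(\cdot-y_j)\big],\qquad\eta_j=e^{-i\theta_j}G_{-\tv_j}\rho.$$
The initial values $y_j(t_0)=z_j-v_j't_0$ and $\theta_j(t_0)=\omega_jt_0+\gamma_j+\gamma_j'+|v_j'|^2t_0/4$ are chosen so that
$$Q_j(t_0)=G_{v_j}e^{i(\omega_jt_0+\gamma_j)}\big[e^{i\gamma_j'+iv_j'\cdot x/2}\phi_{j,\tilde\omega_j}(x-z_j)\big].$$

We say that we work \emph{in the frame $j$} when we apply $G_{-\tv_j}$. We then drop the index $j$, write $\omega$ for $\tilde\omega_j$, and use the linearization at $\phi=\phi_{j,\tilde\omega_j}$, translated by $y(t)$. Let $P_0,P_u,P_s$ be the Riesz projections for $0,i\nu,-i\nu$. With $\mathcal L=-\Delta+V+\omega+DN(\phi)$ we have $\cH\vec\eta=\sigma_3\overrightarrow{\mathcal L\eta}$, and
$$\mathcal L(i\phi)=0,\quad\mathcal L\partial_\omega\phi=-\phi,\quad\text{and if }V=0,\quad\mathcal L\nabla\phi=0,\quad\mathcal L(ix\phi)=-2i\nabla\phi.$$
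By A2) and perturbation theory, these independent vectors span the range of $P_0$. The eigenvalues $\pm i\nu$ stay simple, and they stay imaginary by symmetry. Thus $P_0(t)\vec\eta$ corresponds to the translate by $y(t)$ of
$$c_1i\phi+c_2\partial_\omega\phi+c_3\cdot\nabla\phi+ic_4\cdot x\phi,$$
with real coefficients, and $c_3=c_4=0$ if $V\ne0$. We determine all the $\theta_j,y_j$ by the system
\begin{equation}\label{mod}
\beta:=\dot\theta-\omega=c_2,\qquad\dot y=2c_4.
\end{equation}
The coefficients are pairings of $\vec\eta$ with Schwartz functions. So \eqref{mod} is a Lipschitz system, solvable as long as $u$ exists, and its solution is continuous in $\bfa$.

Let $\cF(t,\bfa)$ be the collection, over all $j$, of the coefficients of $P_0(t)\vec\eta_j$ and $P_u(t)\vec\eta_j$. It has as many components as $\bfa$. At $t=t_0$, expansion of $Q_j(t_0)$ gives, uniformly in $t_0$ and for $|\bfa|\le\eps$,
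\begin{equation}\label{F0}
\cF(t_0,\bfa)=A\bfa+o(|\bfa|)+O(\eps^2),
\end{equation}
with a fixed invertible diagonal matrix $A$. The last term accounts for $u_0$ and for the overlap of different solitons.

Finally put $f=M^{-1}\rho$, $d=\min_j\la x-\tv_jt\ra$, $\varpi=\min\big(d^\sigma/k,(tL)^{3/2}\big)$, and
$$[\rho]_t=\|f\|_2+t\|f\|_\infty+k^{-1}\|d^{-8}f\|_2+\|\varpi\Delta f\|_2,\qquad X(T,\bfa)=|\bfa|+\sup_{t_0\le t\le T}[\rho]_t.$$

\begin{theorem}\label{apriori}
Let $t_0$ be large and $\eps_1=t_0^{-1/8}\eps$. If $X(T,\bfa)\le\eps$ and $\cF(T,\bfa)=0$, then $X(T,\bfa)\les\eps_1$, and $|\beta_j|+|\dot y_j|\les\eps^2/(tL^4)$ on $[t_0,T]$.
\end{theorem}

We first show that this produces the global solution. Fix $T_1>t_0$. Let $\Omega$ be the relatively open set of $(T,\bfa)$, $t_0\le T\le T_1$, for which $u$ exists on $[t_0,T]$ and $X(T,\bfa)<\eps$. At the zeros of $\cF$ in $\Omega$ we have $X\le\eps/2$. By continuous dependence and the continuation criterion, these zeros form a compact subset of $\Omega$. Hence the Brouwer degree of $\cF(T,\cdot)$ on the section $\Omega_T$ does not depend on $T$.

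The section $\Omega_{t_0}$ contains the ball $|\bfa|\le t_0\eps^2$, because
\begin{equation}\label{init}
[\rho]_{t_0}\les t_0^2\|\rho(t_0)\|_\Sigma\les t_0^4(|\bfa|+\eps^2).
\end{equation}
By \eqref{F0}, all zeros of $\cF(t_0,\cdot)$ lie inside this ball and the degree is $\pm1$. So $\cF(T_1,\cdot)$ has a zero $\bfa(T_1)\in\Omega_{T_1}$. Let $\bfa$ be a limit point of $\bfa(T_1)$ as $T_1\to\infty$. The corresponding solution is global and satisfies the bounds of Theorem~\ref{apriori} for all $t$. This proves (i), with $\omega_j^+=\tilde\omega_j$ and $v_j^+=\tv_j$. Parts (ii) and (iii) will follow from \eqref{centre} and Section~\ref{sec:asy}.

\subsection{Expansion of the radiation and of the nonlinear term}

From now on we assume the hypotheses of Theorem~\ref{apriori}. Since $\eps\ge t^{-20}$, any quantity which is $O(t^{-100})$ is $O(\eps^2k^2)$. Also $\eps^{3/2}\le\eps_1$.

Let $f_1$ be the restriction of $\Delta f$ to the set where $\varpi=d^\sigma/k$, and let $f_2=\Delta f-f_1$. Then
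\begin{equation}\label{f12}
\|f_1\|_1+\|d^\sigma f_1\|_2\les\eps k,\qquad\|f_2\|_2\le\eps(tL)^{-3/2}.
\end{equation}
Define $\Phi=(\Delta-1/t)^{-1}f_1$, $h=f-\Phi$ and $f^\flat=e^{t\Delta}f$. In the frame $j$ these functions are translated, so that $f=M^{-1}e^{i\theta}\eta$.

\begin{lemma}\label{struct}
We have
\begin{gather}
\|\Phi\|_1\les\eps L^{-2},\qquad\|\Phi\|_\infty\les\frac\eps{tL},\qquad\big\||\nabla\Phi|^2\big\|_{L^1\cap L^2}\les\frac{\eps^2}{t^2L^3},\label{Phi}\\
\|\Delta h\|_2\les\eps(tL)^{-3/2},\qquad\|\nabla h\|_4^2\les\eps^2t^{-5/2}L^{-3/2},\label{h}\\
|h(x)-h(x')|\les\eps t^{-1}L^{-5/4}\big(|x-x'|/\sqrt t\big)^{5/6},\label{holder}\\
|f(x)-f^\flat(x')|\les|\Phi(x)|+\eps t^{-1}L^{-5/4}\la x-x'\ra_t^{5/6}.\label{osc}
\end{gather}
In each frame, $\|f\|_{(2,-8)}+\|\eta\|_{(2,-10)}\les\eps k$, and
\begin{equation}\label{centre}
|f(x)|+|f^\flat(0)|\les\frac\eps{tL}\la x\ra_t^{5/6},\qquad|f(x)|\les\eps k\log^2(2+|x|).
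\end{equation}
\end{lemma}
\begin{proof}
The kernel of $(1/t-\Delta)^{-1}$ is $(2\pi)^{-1}K_0(|x|/\sqrt t)$. It has $L^1$ norm $t$ and $L^2$ norm $O(\sqrt t)$, and it is $O(L+\log^-|x|)$. This gives the first two bounds in \eqref{Phi}, and $\|\Phi\|_2\les\eps k\sqrt t$. The third follows from $\|\nabla\Phi\|_2^2\le\|f_1\|_1\|\Phi\|_\infty$ and \eqref{GN}.

As $\Delta h=f_2-\Phi/t$ and $\|h\|_\infty\les\eps/t$, we obtain \eqref{h}. The Littlewood--Paley piece of $h$ at frequency $\lambda$ is $O(\min(\|h\|_\infty,\lambda^{-1}\|\Delta h\|_2))$. So the $C^{5/6}$ seminorm of $h$ is $O(\|h\|_\infty^{1/6}\|\Delta h\|_2^{5/6})$, which is \eqref{holder}. Together with $\|e^{t\Delta}\Phi\|_\infty\les\|\Phi\|_1/t$, this gives \eqref{osc}.

Since $\|\Delta f\|_2\les\eps k$, the weighted $H^2$ bounds follow by elliptic regularity. In particular $|f(0)|\les\eps k$. The first bound in \eqref{centre} now follows from \eqref{Phi}--\eqref{osc}. The inequality $|rK_0'(r)|\le1$ and \eqref{f12} give $|\Phi(x)-\Phi(0)|\les\eps k\log(2+|x|)$. With \eqref{holder} this proves the second bound for $|x|\le\sqrt t$; one considers $|x|\le t^{1/4}$ and $|x|\geq t^{1/4}$ separately. For $|x|\ge\sqrt t$ use $|f|\le\eps/t$.
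\end{proof}

Let $\psi_j$ be the translate by $y_j$ of $\beta_j\phi+i\dot y_j\cdot\nabla\phi$, where $\phi=\phi_{j,\tilde\omega_j}$. The equation for $\rho$ is
\begin{equation}\label{rho}
(i\partial_t+\Delta)\rho=\sum_j\Lambda_j+\cR,
\end{equation}
where
\begin{align*}
\Lambda_j&=V_j(x-v_jt)\rho+DN(Q_j)\rho+G_{\tv_j}e^{i\theta_j}\psi_j,\\
\cR&=N(u)-\sum_j\big(N(Q_j)+DN(Q_j)\rho\big)+\sum_{j\ne l}V_j(x-v_jt)Q_l.
\end{align*}
By \eqref{mod}, $|\beta_j|+|\dot y_j|\les\|\eta_j\|_{(-8)}\les\eps k$. So $|y_j|\les t_0\eps$ is small. In the frame $j$, for every $m$,
\begin{equation}\label{Lam}
\|\Lambda_j\|_{(m)}\les\|\eta\|_{(-8)},\qquad\|\Lambda_j\|_{(2,m)}\les\eps k.
\end{equation}

\begin{lemma}\label{nonlin}
We have $\|d^\sigma(\cR-N(\rho))\|_2\les\eps^{3/2}t^{-3/2}$, and $\|\cR\|_{(2,-20)}\les\eps^2k^2$ in each frame. Moreover $J^2\cR=F_1+\sum_lF_{2,l}+F_3$, where
$$\|F_1\|_2\les\frac{\eps^2}{t^{1/2}L^{3/2}},\qquad\|\la x-\tv_lt\ra^\sigma F_{2,l}\|_2\les\frac{\eps^{3/2}}{L^{3/2}},\qquad\|F_3\|_{L^1\cap L^2}\les\frac{\eps^2}{L^3}.$$
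\end{lemma}
\begin{proof}
Let $R(a,b)=N(a+b)-N(a)-DN(a)b$, for bounded $a\ne0$ and $b$. Then
\begin{gather*}
|D_bR|\les|b|,\qquad|D_b^2R|\les1,\qquad|a||D_aD_bR|\les\min(|a|,|b|),\\
|R-N(b)|+|a||D_aR|+|a|^2|D_a^2R|\les\min(|b|^2,|a||b|).
\end{gather*}
For $|b|\le|a|/2$ these follow from Taylor's formula. Otherwise they follow directly from the bounds on $D^lN$.

Consider the region where $\tv_jt$ is the nearest center. There the other $Q_l$ and their derivatives are $O(e^{-c_1(t+d)})$ for some $c_1>0$. By gauge covariance,
$$M^{-1}\cR=R\Big(M^{-1}Q_j,\ f+\sum_{l\ne j}M^{-1}Q_l\Big)+\text{terms containing some }Q_l\text{ or }V_l,\ l\ne j.$$
By \eqref{phi}, $|\nabla^m(M^{-1}Q_j)|\les\la d/t\ra^m|Q_j|$ for $m\le2$. The chain rule therefore gives
\begin{equation}\label{pointw}
|\cR-N(\rho)|\les\Pi+E,\qquad|\Delta(M^{-1}\cR)|\les|f||\Delta f|+|\nabla f|^2+\Pi+E,
\end{equation}
where $\Pi=\la d/t\ra^2\min(|f|^2,e^{-c_0d}|f|)$ and $\|d^\sigma E\|_2=O(t^{-100})$.

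The first claim follows from $\Pi\les d^2e^{-c_0d/2}|f|^{3/2}$. The second follows from \eqref{pointw} and $\|f\|_{(2,-8)}\les\eps k$.

For the third, split $J^2\cR=-4t^2M\Delta(M^{-1}\cR)$ into three parts, dominated by $t^2$ times
$$|f||f_2|+|\nabla h|^2,\qquad|f||f_1|+\Pi+E,\qquad|\nabla\Phi|^2.$$
Divide the middle part according to the nearest center. All terms except $\Pi$ are covered by \eqref{f12}--\eqref{h}. Let $A_0$ be a large constant. On $d\le A_0L$, \eqref{centre} gives
$$t^2\|d^\sigma\Pi\|_2\les\eps^2L^{-4}L^{\sigma+1}\log^4L\les\eps^2L^{-3/2}.$$
On $d\ge A_0L$ the exponential factor gives $\|d^\sigma\Pi\|_2\les\eps^{3/2}t^{-3}$.
\end{proof}

In the frame $j$, let $\varrho=e^{i\theta}\eta$ and $r=\cR+\sum_{l\ne j}\Lambda_l$. The centers are at mutual distance $\gtrsim t$. So \eqref{Lam} and Lemma~\ref{nonlin} give $\|r\|_{(2,-100)}\les\eps^2k^2$. Equation \eqref{rho} reads
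\begin{equation}\label{eta}
(i\partial_t+\Delta)\varrho=\Lambda_j+r,\qquad\text{or}\qquad i\partial_t\vec\eta=\cH(t)\vec\eta+\sigma_3\big(\beta\vec\eta+\vec\psi+\overrightarrow{e^{-i\theta}r}\big).
\end{equation}
The choice \eqref{mod} means that $\sigma_3\vec\psi=-\cH(t)P_0(t)\vec\eta$. Put
\begin{equation}\label{xidef}
\xi=e^{i\theta}P_+(t)\vec\eta=\varrho\,\bfe+e^{i\theta}B(t)\vec\eta.
\end{equation}
Then $P_d(t)\xi=0$ and $\vec\eta=P_d(t)\vec\eta+e^{-i\theta}\xi+\mathcal C(e^{-i\theta}\xi)$. Applying $P_+(t)$ to \eqref{eta}, we get
\begin{equation}\label{xi}
(i\partial_t-\cA(t))\xi=r\bfe+F_0,\qquad\|F_0\|_{(2,m)}\les_m\eps^2k^2.
\end{equation}
Indeed, $e^{-i\theta}F_0=\beta B(t)(\sigma_3-I)\vec\eta+B(t)\sigma_3\overrightarrow{e^{-i\theta}r}-i\dot y\cdot[\nabla,P_+(t)]\vec\eta$, and the operators here are localizing.

\subsection{Proof of Theorem~\ref{apriori}}

We estimate the terms of $X$ in a series of lemmas.

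\begin{lemma}\label{disc}
We have $|\beta|+|\dot y|\les\eps^2/(tL^4)$, $|\bfa|\les\eps^2$, and $\|P_d(t)\vec\eta\|_2\les\eps_1k$. In each frame $\|\eta(t_0)\|_\Sigma\les t_0^4\eps^2$.
\end{lemma}
\begin{proof}
By \eqref{eta} and Lemma~\ref{proj}, with errors measured in $L^2$,
$$\partial_t(P_0\vec\eta)=O(\eps^2k^2),\quad(\partial_t-\nu)(P_u\vec\eta)=O(\eps^2k^2),\quad(\partial_t+\nu)(P_s\vec\eta)=O(\eps^2k^2).$$
Integrate the first two equations backward from $T$, where $\cF=0$. This gives $|\cF(t,\bfa)|\les\eps^2/(tL^4)$, and hence the bound on $\beta$ and $\dot y$. By \eqref{F0}, $|\bfa|\les\eps^2$, and \eqref{init} gives the bound on $\eta(t_0)$. Now integrate the third equation forward, using $e^{-\nu(t-t_0)}\les t_0^2k(t)$.
\end{proof}

Since $\eps^2=t_0^{-20}\eps$, the initial data contribute at most $O(\eps_1)$ to each of the estimates below.

\begin{lemma}\label{local}
In each frame, $\|\xi\|_{(-8)}+\|\eta\|_{(-8)}\les\eps_1k$.
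\end{lemma}
\begin{proof}
Let $\chi=\chi_0(x/t)$, where $\chi_0\in C_c^\infty$ equals one near zero and has support so small that the other centers are at distance $\gtrsim t$ from the support of $\chi$. By \eqref{lens},
$$[i\partial_t+\Delta,\chi]\varrho=Mq_2,\qquad q_2=2\nabla\chi\cdot\nabla f+(\Delta\chi)f.$$
Define
$$\Theta(t)=g(|f^\flat(t,0)|),\qquad q_0=N(f)-\Theta f,\qquad q_1=\chi q_0,$$
and
$$\zeta=e^{i\int_{t_0}^t\Theta}\big(\xi-(1-\chi)\varrho\bfe\big)=e^{i\int_{t_0}^t\Theta}\big(\chi\varrho\bfe+e^{i\theta}B(t)\vec\eta\big).$$
By \eqref{centre}, $|\Theta|\les\eps/(tL)$. From \eqref{eta} and \eqref{xi},
$$(i\partial_t-\cA(t))\zeta=e^{i\int_{t_0}^t\Theta}\big(M(q_1+q_2)\bfe+F'\big),\qquad\|F'\|_{(\sigma)}\les\eps_1k.$$
Here $F'$ consists of $F_0$, $\chi(\cR-N(\varrho))\bfe$, $-\Theta e^{i\theta}B(t)\vec\eta$, and the rapidly decaying terms containing $\chi\Lambda_l$ for $l\ne j$, $(1-\chi)\Lambda_j$, or $(1-\chi)\cV(t)$. Also $\|\zeta\|_{(-8)}=\|\xi\|_{(-8)}+O(\eps t^{-8})$ and $\|P_d(t)\zeta\|_2\les\eps t^{-8}$. By Proposition~\ref{lin}(a) and Lemma~\ref{disc}, it suffices to prove
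\begin{equation}\label{mu}
\mu_t(q_1)+\mu_t(q_2)\les\eps_1t^{-1}L^{-9/4}.
\end{equation}

We begin with the terms involving derivatives of $\chi$. They are supported in an annulus $\mathsf A$ on which $|x|\sim t$. On a slightly larger annulus $f_1=0$, so interior elliptic estimates give
$$\|\nabla f\|_{L^2(\mathsf A)}+t\|\nabla^2f\|_{L^2(\mathsf A)}\les\eps t^{-1/2}.$$
Thus $\|q_2\|_2+t\|\nabla q_2\|_2\les\eps t^{-3/2}$. The gradient form of $\mu_t$ yields $\mu_t(q_2)\les\eps t^{-23/16}$. Since $|q_0|\les\eps|f|/t$ and $|\nabla q_0|\les\eps|\nabla f|/t$, we also have $\|[\Delta,\chi]q_0\|_1\les\eps^2t^{-3/2}$. This contributes $O(\eps^2t^{-23/16})$ to $\mu_t(q_1)$.

Next, $|q_0|\les|f||f-f^\flat(0)|$. So \eqref{Phi}, \eqref{osc} and \eqref{centre} give
$$\int\la x\ra_t^{-4}|q_0|\les\frac\eps{tL}\Big(\|\Phi\|_1+\frac\eps{tL^{5/4}}\int\la x\ra_t^{-7/3}\Big)\les\eps^2t^{-1}L^{-9/4}.$$

It remains to integrate $\Delta q_0$ against $m=\la x\ra_t^{-15/8}$. By \eqref{centre},
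$$|\Delta q_0|\les\frac\eps{tL}\la x\ra_t^{5/6}(|f_1|+|f_2|)+|\nabla\Phi|^2+|\nabla h|^2.$$
Note that $\|m\la x\ra_t^{5/6}\|_2\les\sqrt t$, because $15/8-5/6>1$. By \eqref{f12} and \eqref{Phi}, all terms but the last contribute $O(\eps^2t^{-2}L^{-5/2})$. For the last, let $h_0=h-h(0)$. By \eqref{h} and \eqref{holder},
$$\int m|\nabla h|^2=\frac12\int|h_0|^2\Delta m-\Re\int m\,\bar h_0\Delta h\les\eps^2t^{-2}L^{-5/2}.$$
Hence $t\int m|\Delta q_0|\les\eps^2t^{-1}L^{-5/2}$, and \eqref{mu} follows.
\end{proof}

\begin{lemma}\label{Jlem}
We have $\|\varpi\Delta f\|_2\les\eps_1$.
\end{lemma}
\begin{proof}
In the frame $j$ write $\cA(t)=-\Delta+\cW$, where $\cW=2(\Delta-\omega)E_-+\cV(t)$. With $\mathcal D=x\cdot\nabla+1$, define
$$K=J^2+4t^2\cW=|x|^2+4it\mathcal D+4t^2\cA(t),\qquad\ell_j(t)=\|K\xi\|_{(-8)}.$$
Elliptic regularity for $\cA(t)$ gives
$$\|\xi\|_{(2,-10)}\les t^{-2}\ell_j+\|\xi\|_{(-8)}+t^{-1}\|\nabla\xi\|_{(-9)}.$$
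The last term is absorbed using $\|\nabla\xi\|_{(-9)}^2\les\|\xi\|_{(2,-10)}\|\xi\|_{(-8)}$. By Lemmas~\ref{disc} and \ref{local},
\begin{equation}\label{ell}
\|\xi\|_{(2,-10)}+\|\eta\|_{(2,-10)}\les\eps_1k+t^{-2}\ell_j.
\end{equation}
By \eqref{xidef}, $E_-\xi=e^{i\theta}E_-B(t)\vec\eta$ is localized. Consequently
\begin{equation}\label{Xi}
K\xi=J^2\varrho\,\bfe+\Xi,\qquad\|\Xi\|_{(8)}\les t^2\|\eta\|_{(2,-10)}.
\end{equation}

Since $J$ commutes with $i\partial_t+\Delta$, the terms $t^2[\Delta,\cW]$ cancel in the commutator, and
$$[i\partial_t-\cA(t),K]=8it\cW+4it^2\partial_t\cV(t)-\big[\cW,|x|^2+4it\mathcal D\big].$$
As $t|\dot y|\les1$, the right side applied to $\xi$ has $L^{2,\sigma}$ norm $O(t\|\eta\|_{(2,-10)})$. So \eqref{xi} and \eqref{ell} give
\begin{equation}\label{Kxi}
(i\partial_t-\cA(t))K\xi=J^2r\,\bfe+F_4,\qquad\|F_4\|_{(\sigma)}\les\eps_1L^{-2}+t^{-1}\ell_j.
\end{equation}
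Here $K\xi\in C_tL^2$ and the right side is bounded in $L^2$ on $[t_0,T]$, so Duhamel's formula is justified.

The source $J^2r$ contains the large terms $J^2\Lambda_l$, $l\ne j$, which we now remove. Let $\Xi_j$ and $\Upsilon_j$ be the first components of $\Xi$ and of $\cV(t)K\xi+F_4$. Like $\rho$ and $\Lambda_j$, these scalar functions are carried from one frame to another by Galilean transformations. Subtract $J^2$ of the first equation in \eqref{eta} from the first component of \eqref{Kxi}. The result is
$$(i\partial_t+\Delta)\Xi_j=\Upsilon_j-J^2\Lambda_j.$$
Now set, in the frame $j$,
$$Z=K\xi+\sum_{l\ne j}\Xi_l\,\bfe.$$
By \eqref{Xi} and Lemma~\ref{struct}, the added terms have $L^{2,-8}$ norm $O(\eps t^{-7})$. Using Lemma~\ref{nonlin}, we obtain
\begin{equation}\label{Z}
(i\partial_t-\cA(t))Z=\Big(F_1+F_3+\sum_{l\ne j}(\Upsilon_l+F_{2,l})\Big)\bfe+F',
\end{equation}
where $F'=F_4+F_{2,j}\bfe-\cV(t)\sum_{l\neq j}\Xi_l\bfe$. Since $P_d(t)\cA(t)\xi=0$, \eqref{ell} shows that
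$$\|F'\|_{(\sigma)}+\|P_d(t)Z\|_2\les\eps_1L^{-3/2}+t^{-1}\ell_j.$$

Let
$$\mathcal N=\max_j\sup_{t_0\le t\le T}t^{-1/2}L^{3/2}\|\ell_j\|_{L^2[t_0,t]},$$
which is finite. In the frame $l$, the source $\Upsilon_l+F_{2,l}$ has $L^2([t_0,t];L^{2,\sigma})$ norm $O((\mathcal N+\eps_1)t^{1/2}L^{-3/2})$. Apply Proposition~\ref{lin}(b) to \eqref{Z}. By Lemma~\ref{smooth}, the data, $F_1$ and $F_3$ contribute $O(\eps_1t^{1/2}L^{-3/2})$ to the free solution. Divide the sources with $l\ne j$ into dyadic time intervals. By Lemma~\ref{cross} they contribute
$$L^{1/2}\sum_{S\le t}S^{1/4}(\mathcal N+\eps_1)\les t_0^{-1/8}(\mathcal N+\eps_1)t^{1/2}L^{-3/2}.$$
Therefore $\mathcal N\les\eps_1+t_0^{-1/8}\mathcal N$, and so $\mathcal N\les\eps_1$.

Finally, regard \eqref{Z} as an equation for $i\partial_t-\cA_0$ with the additional source $\cV(t)Z$. Apply Lemma~\ref{smooth} to each localized source in its own frame. This gives
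$$\|Z(t)\|_2\les\eps_1t^{1/2}L^{-3/2}.$$
In particular $\ell_j\les\eps_1t^{1/2}$. By \eqref{ell} and \eqref{Xi}, $\|\Xi\|_{(8)}\les\eps_1t^2k$ in every frame. The first component of $Z$ is $J^2\rho+\sum_l\Xi_l$, and $4t^2|\Delta f|=|J^2\rho|$. We use $\varpi\le(tL)^{3/2}$ on $Z$ and $\varpi\le d^\sigma/k$ on the $\Xi_l$ to conclude.
\end{proof}

\begin{lemma}\label{sup}
We have $\|f\|_2+t\|f\|_\infty\les\eps_1$.
\end{lemma}
\begin{proof}
Write \eqref{rho} as $(i\partial_t+\Delta)\rho=N(\rho)+\mathsf S$. By \eqref{Lam} and Lemmas~\ref{nonlin} and \ref{local}, $\|\mathsf S\|_{L^1\cap L^2}\les\eps_1k$. Since $g$ is real, $\frac d{dt}\|\rho\|_2\le\|\mathsf S\|_2$, which gives the $L^2$ bound.

By Lemma~\ref{Jlem}, \eqref{f12} holds with $\eps_1$ in place of $\eps$. Using $f^\flat-f=\int_0^te^{s\Delta}\Delta f\,ds$, we obtain
\begin{equation}\label{flat}
\|f-f^\flat\|_\infty\les\frac{\eps_1}{tL},\qquad\|f-f^\flat\|_2\les\frac{\eps_1}{\sqrt t}.
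\end{equation}
Let $\Gamma(t,\xi)=tf^\flat(t,t\xi)$, where now $\xi\in\R^2$. By \eqref{lens},
\begin{equation}\label{ode}
i\partial_t\Gamma=g(|\Gamma|/t)\Gamma+t\,\mathcal E(t,t\xi),
\end{equation}
where
$$\mathcal E=-(1+i)e^{t\Delta}\Delta f+e^{t\Delta}(M^{-1}\mathsf S)+\big(e^{t\Delta}N(f)-N(f^\flat)\big).$$
The first two terms are $O(\eps_1t^{-2}L^{-3/2})$ in $L^\infty$. By \eqref{Phi} and \eqref{osc}, the third term at $x'$ is bounded by a constant times
$$\|f\|_\infty\,e^{t\Delta}\big[|f-f^\flat(x')|\big](x')\les\eps^2t^{-2}L^{-5/4}.$$
Thus $t\|\mathcal E\|_\infty\les\eps_1t^{-1}L^{-5/4}$, which is integrable. Since $g$ is real, $\|\Gamma(t)\|_\infty\les\eps_1$. Now use \eqref{flat}.
\end{proof}

Lemmas~\ref{disc}--\ref{sup} prove Theorem~\ref{apriori}.

\subsection{Asymptotics of the radiation}\label{sec:asy}

The preceding estimates hold for all $t$ for the global solution constructed above, by passage to the limit. Part (ii) of Theorem~\ref{main1} is \eqref{centre} together with $\|f\|_\infty\le\eps/t$.

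To prove (iii) we also bound $\mathcal E$ in $L^2$. Its first two terms are $O(\eps t^{-3/2})$. By Lemma~\ref{struct}, $\Delta N(f)$ is the sum of a function with $L^1$ norm $O(\eps^2t^{-2})$ and one with $L^2$ norm $O(\eps^2t^{-5/2})$. Hence $\|(e^{t\Delta}-1)N(f)\|_2\les\eps^2t^{-3/2}$. By \eqref{flat}, $N(f)-N(f^\flat)$ obeys the same bound. So $\|\mathcal E\|_2\les\eps t^{-3/2}$.

Put $\Psi(t)=\int_{t_0}^tg(|\Gamma(s)|/s)\,ds$. By \eqref{ode}, $e^{i\Psi}\Gamma$ converges uniformly to a bounded continuous function $W_0$, and $\|e^{i\Psi}\Gamma-W_0\|_2\les\eps t^{-1/2}$. Since $g$ is Lipschitz near zero,
$$\Psi(t)-\int_{t_0}^tg(|W_0|/s)\,ds$$
converges in $L^2$, at the rate $\eps t^{-1/2}$, to a real function $\Psi_\infty$. Set $W=e^{-i\Psi_\infty}W_0$. With \eqref{flat}, this gives the $L^2$ asymptotics and the uniform convergence of $t|\rho(t,t\xi)|$. Finally $|\Gamma(t,v_j^+)|\les\eps/L$ by \eqref{centre}, so $|W|$ vanishes at $v_j^+$. This completes the proof of Theorem~\ref{main1}.

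\section{Small soliton case}

\begin{proof}[Proof of Theorem~\ref{main2}]
Fix $V=V_j$. Let $\varphi>0$ be the normalized eigenfunction of $H=-\Delta+V$, with eigenvalue $-\omega_*$. By the implicit function theorem in real valued $H^2$, the problem
$$(H+\omega)\psi+s|\psi|^{p-1}\psi=0,\qquad\la\psi,\varphi\ra=1,$$
has a $C^1$ curve of solutions $(\omega(s),\psi(s))$ through $(\omega_*,\varphi)$. It satisfies $\omega'(0)=-\int\varphi^{p+1}\ne0$. For small $s$, the operator $H+s|\psi|^{p-1}$ has only one eigenvalue near $-\omega_*$, and it is the lowest one. Hence $\psi>0$. When $s/\lambda>0$, the functions $\phi=(s/\lambda)^{1/(p-1)}\psi$ are solitons, and they satisfy A1).

Let $\cH_*=\sigma_3(H+\omega_*)$ and $c=\omega_*/2$. The spectrum of $\cH_*$ in the strip is zero, with multiplicity two, and $\cH_*$ satisfies A3) by \eqref{EG}. The bounds \eqref{phi} hold uniformly as $s\to0$. So $\cV$ is bounded in $\mathcal S$ and tends to $\sigma_3V$ uniformly. By Lemma~\ref{proj}, $\cH$ satisfies A3) for small $s$. Its spectrum in the strip has total multiplicity two, which is exhausted by the generalized null vectors $i\phi$ and $\partial_\omega\phi$. Thus A2) holds with no unstable eigenvalue.
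\end{proof}

\end{document}
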